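\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lec}{\preccurlyeq}

\title{Higher Order Twists of $\GL(2)$ $L$-functions at the Central Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

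\begin{document}

\begin{abstract}
Let $n\geq 3$, let $K$ be a number field containing the $n$-th roots of unity, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL(2)$ over $K$. We prove an asymptotic formula for the first moment of $L(\frac12,\pi\otimes\chi_q)$, where $\chi_q$ runs over $n$-th order residue symbols of squarefree conductor $q$. The result is unconditional, and the leading constant is never zero. At the central point, such a formula was previously known only for $n=3$ and $K=\Q(\sqrt{-3})$, for an average with correction factors. We deduce that distinct representations have linearly independent sequences of twisted central values.

The proof uses an unbalanced approximate functional equation. A recursion and an amplification by $n$-th powers give cancellation between Hecke eigenvalues and Gauss sums. This lets us evaluate a principal sum that is longer than the family. The dual sum is bounded by factoring the conductor. No metaplectic forms are used.
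\end{abstract}

\maketitle

\section{Introduction and Main Results}

The moment conjectures of \cite{KS,CFKRS} predict the mean of the central values in any natural family of $L$-functions. This paper concerns the twists of a fixed cusp form on $\GL(2)$ by characters of a fixed order $n$.

Let $n\geq 3$ and let $K$ be a number field containing the $n$-th roots of unity. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\mathbb{A}_K)$ with unitary central character $\omega$. Fix a finite set $S$ of places containing the archimedean ones, those above $n$, and those where $K/\Q$ or $\pi$ ramifies. We take $S$ so large that the ring of $S$-integers is principal. Let $I$ be the set of nonzero integral ideals prime to $S$, and write $|m|$ for the norm of $m$. Each $q\in I$ has a power residue character $\chi_q$ and a class $[q]$ in a finite ray class group $R$ (see Section \ref{chars}). Our family is
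\[\cF_n=\{q\in I\;:\;\mu^2(q)=1,\ [q]=1\}.\]
For $q\neq 1$ in $\cF_n$, the Hecke character $\chi_q$ has order $n$ and conductor $q$. When $n=3$, $K=\Q(\sqrt{-3})$ and $S=\{\infty,\sqrt{-3}\}$, these are the usual cubic symbols with $q\equiv 1\pmod 9$. The family has unitary symmetry, so one expects
\begin{equation}\label{expected}
\sum_{q\in\cF_n,\ |q|\leq X}L(\tfrac12,\pi\otimes\chi_q)\sim C_\pi X.
\end{equation}

For quadratic twists, first moments go back to Bump, Friedberg and Hoffstein \cite{BuFH}, Murty and Murty \cite{MM}, and Iwaniec \cite{Iw}. The second moment was obtained by Li \cite{Li}. For $n\geq 3$ with $\GL(1)$ in place of $\GL(2)$, the first two moments are known; see \cite{FHL,Luo04,DdFDS,DIPP}.

Much less is known for $n\geq 3$ on $\GL(2)$. Brubaker, Friedberg and Hoffstein \cite{BrFH} treated $n=3$ and $K=\Q(\sqrt{-3})$ by double Dirichlet series. Their average includes moduli that are not squarefree and carries correction factors, and their method relies on identities special to cubic Gauss sums. For general $n$, Chinta, Friedberg and Hoffstein \cite{CFH} obtained asymptotics when $\Re(s)>2/3$. At the central point, Brubaker, Bucur, Chinta, Frechette and Hoffstein \cite{BBCFH} showed that one nonvanishing twist of order $n$ forces infinitely many. As far as we know, \eqref{expected} had not been proved for any $n\geq 3$, nor had a version with correction factors for any $n\geq 4$. We prove it in all cases, with a twist.

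\begin{theorem}\label{Main}
Let $n\geq 3$ and let $K,\pi,S$ be as above. Fix $r\in I$. As $X\to\infty$, we have
\[\sum_{\substack{q\in\cF_n\\ |q|\leq X}}L(\tfrac12,\pi\otimes\chi_q)\chi_q(r)=C_\pi(r)X+O\left(\frac{X(\log\log X)^4}{(\log X)^{1/2}}\right),\]
for the explicit constant $C_\pi(r)$ given in \eqref{constant}. Moreover $C_\pi(1)\neq 0$.
\end{theorem}

We do not assume that $\pi$ is self-dual or that it satisfies the Ramanujan conjecture. The constants $C_\pi(r)$ determine $\pi$, and this has the following consequence.

\begin{corollary}\label{Independence}
Let $\pi_1,\dots,\pi_t$ be pairwise non-isomorphic representations as above, all unramified outside $S$, and let $z_1,\dots,z_t\in\mathbb{C}$ not all be zero. For any $\epsilon>0$ and all large $X$, there are $\gg X^{1-\epsilon}$ ideals $q\in\cF_n$ with $|q|\leq X$ and
\[\sum_{i=1}^t z_iL(\tfrac12,\pi_i\otimes\chi_q)\neq 0.\]
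In particular, $\pi$ is determined by the central values of its twists of order $n$.
\end{corollary}

\begin{remark}
We do not obtain a power saving in Theorem \ref{Main}. The error term comes from conductors with no prime factor in a convenient range, for which we cannot exploit the oscillation of the root number. For $n=4$ the implied constant is ineffective, because we use Siegel's theorem.
\end{remark}

We now describe the proof. The approximate functional equation gives a principal sum and a dual sum, whose lengths have product $X^2$. If both have length $X$, then even a perfect large sieve would only bound them by $X^{1+\epsilon}$. The best large sieve for characters of order $n$, due to de Faveri \cite{dF}, exceeds the perfect one by a factor $X^{1/n}$ in this range. That loss is known to be real for $n=3,4$ \cite{DR,dFDH}. So we must use the nature of the coefficients $\lambda(m)$ of $\pi$.

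We take the lengths to be $X^{1+1/(2n)}$ and $X^{1-1/(2n)}$. Poisson summation in $q$ produces sums of $\lambda(m)g(m)\overline{\chi_m(u)}$ over $m$, where $g(m)$ is a normalized Gauss sum. We bound their mean square over a long range of $u$ by a recursion. Such a sum barely changes when $u$ is multiplied by an $n$-th power, so the long mean square contains many copies of a short one. This gives a power saving, and leads to the mean value formula of Theorem \ref{MeanValue}. That formula evaluates the principal sum, and also twisted second moments of the dual sum. We then split a small prime off $q$ and use the Cauchy--Schwarz inequality to exploit the root number. For $n=4$ the root number is multiplicative and needs a separate argument.

Several of these devices are borrowed. The recursion, in which a sum is lengthened by positivity before Poisson summation, is that of Heath-Brown \cite{HB95}. Li \cite{Li} combined it with the $\GL(2)$ functional equation for quadratic twists, and lengthened sums by squares. Amplification by sixth powers appears in recent work on zero-free half-planes \cite{OAI,Liu}, none of whose results we use. Bilinear forms in Gauss sums go back to Heath-Brown and Patterson \cite{HBP}. Factoring the conductor to control root numbers is an idea of Luo \cite{Luo05}, developed by Radziwi\l\l{} and Yang \cite{RY}. We reach the whole family through Ramar\'e's identity, as in \cite{MR}.

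\section{Background and Preliminaries}

Implied constants may depend on $n,K,S,\pi,r$ and $\epsilon$. Sums over ideals run over $I$, and $p$ denotes a prime in $I$. We write $m\approx m'$ if $m/m'$ is the $n$-th power of a fractional ideal. Let $\zeta^S$ be the zeta function of $K$ without its factors at $S$, and let $\rho$ be its residue at $1$.

A \emph{weight} is a smooth function on $[0,\infty)$ that is constant on $[0,\frac14]$ and zero on $[4,\infty)$. It is \emph{dyadic} if the constant is zero. We write $\widetilde W$ for the Mellin transform of $W$, and we fix a weight $W_0$ with $\mathbf{1}_{[0,1]}\leq W_0\leq 1$.

In each estimate, all lengths and norms are at most a fixed power of a parameter $T\geq 2$. We write $x\lec y$ if $x\ll_\epsilon T^\epsilon y$ for every $\epsilon>0$. Here the implied constant may depend polynomially on finitely many derivatives of the weights involved. The polynomial and the number of derivatives may depend on $\epsilon$.

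\subsection{Characters of Order $n$}\label{chars}

Fix an ideal $\mathfrak c$ supported on $S$ such that every $x\equiv 1\pmod{\mathfrak c}$ is a local $n$-th power at all places of $S$. Let $R$ be the quotient of the ray class group modulo $\mathfrak c$ by its $n$-th powers. We use the characters $\chi_a$, $a\in I$, of Friedberg, Hoffstein and Lieman \cite[Section 1]{FHL}; see also \cite[Section 2]{dF}. Each is the Kummer character of an element of $K^\times$ whose valuations outside $S$ agree with those of $a$ modulo $n$. We set $\chi_a(b)=0$ if $(a,b)\neq 1$. The following properties are all that we need.

\begin{enumerate}
\item The symbol $\chi_a(b)$ is completely multiplicative in $a$ and in $b$, and its nonzero values are $n$-th roots of unity.
\item The part of the conductor of $\chi_a$ outside $S$ is $a^*=\prod_{n\nmid\ord_p a}p$.
\item The local components of $\chi_a$ at $S$ depend only on $[a]$, and are trivial if $[a]=1$.
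\item We have $\chi_a(b)=\langle a,b\rangle\chi_b(a)$. The root of unity $\langle a,b\rangle$ depends only on $[a]$ and $[b]$, and equals $1$ if either class is trivial.
\end{enumerate}
The letter $\xi$ always denotes a character of $R$.

It is convenient to write diagonal terms as expectations. Let $\X(p)$ be independent random variables, equal to $0$ with probability $1/|p|$ and otherwise uniform on the $n$-th roots of unity. Extend $\X$ completely multiplicatively. Then
\begin{equation}\label{model}
\E\big[\X(m)\overline{\X(m')}\big]=\mathbf{1}_{m\approx m'}\,\frac{\varphi(mm')}{|mm'|}.
\end{equation}

\subsection{Gauss Sums and Poisson Summation}

For a character $\psi_p$ of $K_p^\times$ of conductor $p$, let $\varepsilon_p(\psi_p)$ be its local root number for the standard additive character. This is a normalized Gauss sum. For unitary $\psi_p$ and unramified $\nu$ we have \cite[Section 3]{Tate}
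\begin{equation}\label{local}
\varepsilon_p(\psi_p\nu)=\nu(p)\varepsilon_p(\psi_p),\qquad \varepsilon_p(\overline{\psi_p})=\psi_p(-1)\overline{\varepsilon_p(\psi_p)}.
\end{equation}
For $\psi=\xi\chi_j$ put $\varepsilon^S(\psi)=\prod_{p\mid j^*}\varepsilon_p(\psi_p)$. For squarefree $a$ put $g(a)=\varepsilon^S(\chi_a)$, so that $|g(a)|=1$.

\begin{lemma}\label{Gauss}
Let $a,b,k$ be pairwise coprime, with $a,b$ squarefree. Put $k_1=kk^*$ and $k_2=k^{n-1}k^*$. Then
\begin{align}
g(ab)&=g(a)g(b)\chi_a(b)\chi_b(a),\label{twisted}\\
\varepsilon^S(\xi\chi_k\chi_a\overline{\chi_b})&=\kappa\, g(a)\chi_a(k_1)\,\overline{g(b)\chi_b(k_2)},\label{split}
\end{align}
where $|\kappa|=1$ and $\kappa$ depends only on $\xi,k,[a],[b]$.
\end{lemma}

\begin{proof}
The first formula is immediate from \eqref{local}. In the second, the primes dividing $k^*$, $a$ and $b$ contribute respectively
\[\varepsilon^S(\xi\chi_k)\chi_a(k^*)\overline{\chi_b(k^*)},\qquad g(a)\xi(a)\chi_k(a)\overline{\chi_b(a)},\qquad \pm\overline{g(b)}\xi(b)\chi_k(b)\chi_a(b).\]
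The sign is $\prod_{p\mid b}\chi_{b,p}(-1)=\prod_{v\in S}\chi_{b,v}(-1)$, which depends only on $[b]$. Now apply reciprocity.
\end{proof}

\begin{lemma}\label{Poisson}
Let $\psi$ be the primitive character inducing $\xi\chi_j$, let $W$ be a weight, and let $H>0$. Then
\[\sum_u\psi(u)W\Big(\frac{|u|}{H}\Big)=\mathbf{1}_{\psi=1}\,\rho\widetilde W(1)H+\frac{\varepsilon^S(\psi)H}{|j^*|^{1/2}}\sum_h\overline{\psi(h)}\,\check W\Big(\frac{|h|H}{|j^*|}\Big),\]
where, for any $\sigma<1$,
\[\check W(y)=\frac{1}{2\pi i}\int_{(\sigma)}\widetilde W(s)\gamma(s)y^{s-1}\,ds.\]
The function $\gamma$ depends only on $\xi$ and $[j]$. The product $\widetilde W\gamma$ is holomorphic for $\Re(s)<1$ and decays rapidly on vertical lines there.
\end{lemma}

\begin{proof}
The functional equation reads $L^S(s,\psi)=\gamma(s)\varepsilon^S(\psi)|j^*|^{1/2-s}L^S(1-s,\overline\psi)$, where $\gamma$ is the product of Tate's local gamma factors at $S$. This product is holomorphic and of polynomial growth in vertical strips inside $\Re(s)<1$. It vanishes at $0$ because of the complex places, which cancels the only possible pole of $\widetilde W$. The formula follows by Mellin inversion and a shift of contour.
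\end{proof}

Since $\check W(y)\ll y^{-1/2}(1+y)^{-2}$, the dual term is $O(|j^*|^{1/2})$. Detecting $(u,j)=1$ by M\"obius inversion, we get
\begin{equation}\label{PV}
\sum_u\chi_j(u)W_0\Big(\frac{|u|}{H}\Big)=\rho\widetilde W_0(1)H\,\E[\X(j)]+O\big(\tau(j)|j^*|^{1/2}\big).
\end{equation}

\subsection{$\GL(2)$ $L$-functions over $K$}

Write $L^S(s,\pi)=\sum_m\lambda(m)|m|^{-s}$, and let $L_S(s,\pi)$ be the product of the Euler factors at the finite places of $S$. By Blomer and Brumley \cite{BB}, the Ramanujan conjecture holds up to the exponent $\theta=7/64$ at every place. In particular $|\lambda(p^j)|\leq (j+1)|p|^{j\theta}$. Rankin--Selberg theory for $\pi$ and for its adjoint lift \cite{GJ} gives
\begin{equation}\label{RS}
\sum_{|p|\leq x}\frac{|\lambda(p)|^2}{|p|}\leq\log\log x+O(1),\qquad \sum_{|p|\leq x}\frac{|\lambda(p)|^4}{|p|}\ll\log\log x.
\end{equation}

Call $p$ \emph{large} if $|p|>10$. Put $\lambda_0(m)=\lambda(m)$ if $m$ is a product of distinct large primes, and $\lambda_0(m)=0$ otherwise. Define $\lambda_1$ by $\lambda=\lambda_0*\lambda_1$, and put $\lambda^+=|\lambda_0|*|\lambda_1|$. Let $\varpi$ be completely multiplicative with $\varpi(p)=1+|\lambda_0(p)|^2$.

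\begin{lemma}\label{Coefficients}
The following hold.
\begin{enumerate}
\item[(i)] We have $\lambda_1(p)=0$ for large $p$, and $\sum_k|\lambda_1(k)||k|^{-1/2-\epsilon}<\infty$.
\item[(ii)] The sum of $\lambda^+(v)\lambda^+(v')|vv'|^{-9/20}$ converges, when taken over the pairs $v\approx v'$ such that no large prime divides both exactly once.
\item[(iii)] The sum of $\lambda^+(m)\lambda^+(m')|mm'|^{-1/2}$ over $m\approx m'$ with $|m|,|m'|\leq X$ is $O(\log X)$.
\item[(iv)] We have $\sum_{|d|\leq D}\varpi(d)\ll D^{1+\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $p$ we have $\lambda_1(p^j)=\sum_{i\leq j}(-\lambda(p))^i\lambda(p^{j-i})$. Hence $\lambda_1(p)=0$, $|\lambda_1(p^2)|\leq 1+|\lambda(p)|^2$, and $\lambda^+(p^j)\leq 8(2|p|^\theta)^j$. Note that $2|p|^{\theta-9/20}<0.9$ and $3(9/20-\theta)>1$. At the other primes, $\lambda^+(p^j)=|\lambda(p^j)|$.

If $i\equiv j\pmod n$, then either $i=j\leq 1$ or $i+j\geq 3$. So the Euler factor of (ii) at a large prime is $1+O(|p|^{-3(9/20-\theta)})$, and that of (iii) is $1+|\lambda(p)|^2/|p|+O(|p|^{-3(1/2-\theta)})$. With \eqref{RS} this gives (i)--(iii). Part (iv) follows from \eqref{RS} and $\varpi(p)\leq\frac34|p|$.
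\end{proof}

For $q\in\cF_n$, the twist by $\chi_q$ does not change $\pi$ at $S$. It multiplies the conductor by $q^2$ and, by \eqref{local}, the root number by $\omega(q)g(q)^2$. Also $\chi_q(m)=\chi_m(q)$. We apply \cite[Theorem 5.3]{IK}, absorbing $L_S(s,\pi)$ into the gamma factor. As in \cite{BY,Ham}, we make the length of the dual sum independent of $q$.

\begin{proposition}\label{AFE}
For $q\in\cF_n$ and $B>0$ we have
\[L^S(\tfrac12,\pi\otimes\chi_q)=\cA(q)+\varepsilon_0\,\omega(q)g(q)^2\,\overline{\cB(q)},\]
where $\varepsilon_0$ is a constant of modulus one and, for any $h\in I$,
\[\cA(h)=\sum_m\frac{\lambda(m)\chi_m(h)}{|m|^{1/2}}V_\pi\Big(\frac{|m|B}{|h|^2}\Big),\qquad \cB(h)=\sum_m\frac{\lambda(m)\chi_m(h)}{|m|^{1/2}}V_\pi\Big(\frac{|m|}{B}\Big).\]
Here, writing the completed $L$-function of $\pi$ as $\gamma_\pi(s)L^S(s,\pi)$,
\[V_\pi(y)=\frac1{2\pi i}\int_{(1)}\frac{\gamma_\pi(\frac12+s)}{\gamma_\pi(\frac12)}e^{s^2}y^{-s}\frac{ds}{s}.\]
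\end{proposition}

Shifting the contour gives $V_\pi(y)=1+O(y^{1/4})$ and $y^jV_\pi^{(j)}(y)\ll_{j,A}(1+y)^{-A}$. From now on
\[\delta=\frac1{2n},\qquad B=X^{1-\delta}.\]
The principal sum and the dual sum are
\[\cM_1=\sum_{\substack{q\in\cF_n\\X<|q|\leq 2X}}\chi_q(r)\cA(q),\qquad \cM_2=\sum_{\substack{q\in\cF_n\\X<|q|\leq 2X}}\chi_q(r)\omega(q)g(q)^2\overline{\cB(q)}.\]

\begin{theorem}\label{Asymptotics}
There is $\eta_0>0$ such that
\[L_S(\tfrac12,\pi)\cM_1=C_\pi(r)X+O(X^{1-\eta_0})\qquad\text{and}\qquad \cM_2\ll \frac{X(\log\log X)^4}{(\log X)^{1/2}},\]
where
\begin{equation}\label{constant}
C_\pi(r)=\frac{\rho\,L_S(\frac12,\pi)}{\#R\;\zeta^S(2)}\sum_{mr\approx 1}\frac{\lambda(m)}{|m|^{1/2}}\prod_{p\mid mr}\Big(1+\frac1{|p|}\Big)^{-1}.
\end{equation}
\end{theorem}

Summing over dyadic ranges gives the formula in Theorem \ref{Main}. We check that $C_\pi(1)\neq0$ in Lemma \ref{Nonzero}.

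\section{The Principal Sum}

Both parts of Theorem \ref{Asymptotics} rest on the following mean value formula. Put $\Phi(x)=x^{1/2}+x^{1/(2n)}$.

\begin{theorem}\label{MeanValue}
Let $W$ be a weight, let $V_1,V_2$ be dyadic weights, and let $H,Z\geq 1$ and $M_1,M_2\geq\frac14$. Let $|k|,|\ell_1|,|\ell_2|\leq Z$, and put $\alpha_i(m)=\lambda_0(m)\chi_m(\ell_i)|m|^{-1/2}V_i(|m|/M_i)$. Define $\mathcal E$ by
\begin{multline}\label{defE}
\sum_uW\Big(\frac{|u|}H\Big)\xi(u)\chi_k(u)\sum_{m_1,m_2}\alpha_1(m_1)\chi_{m_1}(u)\overline{\alpha_2(m_2)\chi_{m_2}(u)}\\
=\mathbf{1}_{\xi=1}\,\rho\widetilde W(1)H\sum_{m_1,m_2}\alpha_1(m_1)\overline{\alpha_2(m_2)}\,\E\big[\X(km_1)\overline{\X(m_2)}\big]+\mathcal E.
\end{multline}
Then $\mathcal E\lec Z^{O(1)}H\,\Phi(M_1/H)\,\Phi(M_2/H)$.
\end{theorem}

When $M_2=1$ and $Z$ is small, this saves a power of $H$ for $M_1$ almost as large as $H^{1+1/n}$.

\subsection{Bounding the Error Term}

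We begin with Poisson summation for general coefficients.

\begin{lemma}\label{Transform}
For $i=1,2$, let $\alpha_i\ll T^{O(1)}$ be supported on squarefree ideals that are prime to $k$, lie in a single class, and have norm in $[M_i/4,4M_i]$. Define $\mathcal E$ by \eqref{defE}. Then
\[\mathcal E\lec 1+\frac{H}{\sqrt{M_1M_2}}\int_{-\infty}^\infty\sum_{d,f}\sum_{e\mid dk}\frac{|d|}{|e|}\sum_{|h|\leq U_{d,e}}|\cS_1\cS_2|\,\Omega(t)\,dt,\qquad U_{d,e}=T^\epsilon\frac{|ek|M_1M_2}{|d|^2H}.\]
Here $\Omega$ is rapidly decaying and depends only on $W$ and $\epsilon$, and
\[\cS_i=\sum_m\alpha_i(dfm)g(m)\chi_m(k_ief^2)\overline{\chi_m(h)}\Big(\frac{|dfm|}{M_i}\Big)^{\epsilon-1/2\pm it},\]
with $k_1,k_2$ as in Lemma \ref{Gauss}.
\end{lemma}

\begin{proof}
Write $m_1=da$ and $m_2=db$ with $(a,b)=1$. Once $d$ is fixed, so are $[a]$ and $[b]$. The function of $u$ being summed is $\mathbf 1_{(u,dk)=1}\psi(u)$, where $\psi=\nu\chi_a\overline{\chi_b}$ and $\nu$ is the primitive character inducing $\xi\chi_k$. Remove the coprimality condition by a sum over $e\mid dk$, and apply Lemma \ref{Poisson} with length $H/|e|$.

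The character $\psi$ is trivial exactly when $a=b=1$, $k\approx 1$ and $\xi=1$. By \eqref{model}, the polar terms give the main term of \eqref{defE}. By \eqref{split}, what remains is
\begin{multline*}
\mathcal E=\sum_d\sum_{e\mid dk}\frac{\kappa\mu(e)\nu(e)H}{|e||k^*|^{1/2}}\sum_h\overline{\nu(h)}\sum_{(a,b)=1}\frac{1}{|ab|^{1/2}}\check W\Big(\frac{|h|H}{|ek^*ab|}\Big)\\
\times\alpha_1(da)g(a)\chi_a(k_1e)\overline{\chi_a(h)}\;\overline{\alpha_2(db)g(b)\chi_b(k_2e)}\,\chi_b(h).
\end{multline*}
Neither $\kappa$ nor $\check W$ depends on $a,b$. The terms with $|h|>U_{d,e}$ contribute $O(1)$. In the others, write $\check W$ as an integral on $\Re(s)=1-\epsilon$. Then remove $(a,b)=1$ by M\"obius inversion, with a common divisor $f$. By \eqref{twisted}, $g(fm)$ equals $g(m)\chi_m(f^2)$ times a unimodular factor depending only on $f$ and $[m]$. The two sums now separate, and the lemma follows.
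\end{proof}

\subsubsection{The recursion}

Given a class $C\in R$, an ideal $\mathfrak n$ and a dyadic weight $V$, define
\begin{align*}
\cP(M;h)&=\sum_{m\in C,\ (m,\mathfrak n)=1}\lambda_0(m)\chi_m(h)V(|m|/M),\\
\cG(M;\ell,u)&=\sum_{m\in C,\ (m,\mathfrak n)=1}\lambda_0(m)g(m)\chi_m(\ell)\overline{\chi_m(u)}V(|m|/M).
\end{align*}
We call $(C,\mathfrak n,V)$ the \emph{data} and omit them from the notation. Both sums are empty if $M<\frac14$. Put also
\[\cL_A(h)=\sum_\xi\int_{-\infty}^\infty|L(\tfrac12+it,\pi\otimes\xi\chi_h)|^2\frac{dt}{(1+|t|)^A},\]
where the twist is by the primitive character. These $L$-functions are entire, since $\pi$ is cuspidal.

Comparing Euler products gives
\begin{equation}\label{factor}
\sum_{(m,\mathfrak n)=1}\frac{\lambda_0(m)\xi(m)\chi_h(m)}{|m|^s}=L(s,\pi\otimes\xi\chi_h)E(s).
\end{equation}
At a large prime $p\nmid\mathfrak nh$, the factor of $E$ is $1+(\omega(p)-\lambda(p)^2)x^2+\lambda(p)\omega(p)x^3$ with $x=\xi(p)\chi_h(p)|p|^{-s}$. By \eqref{RS} and Lemma \ref{Coefficients}(i), the Dirichlet series $E$ and $1/E$ converge absolutely on $\Re(s)=\frac12+\epsilon$, with absolute sums $O(|\mathfrak nh|^\epsilon)$. Only the terms of $E$ of norm at most $4M$ affect $\cP(M;h)$. So reciprocity and Mellin inversion on the critical line give
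\begin{equation}\label{pointwise}
|\cP(M;h)|^2\lec M\cL_A(h)
\end{equation}
for any fixed $A$ and any data.

For $0\leq\alpha\leq1$, let $\mathbf H(\alpha)$ be the following statement: for every $\epsilon>0$ there is $A$ such that
\[\sum_{\substack{j,h\\ |j^2h|\leq N}}\varpi(j)\cL_A(j^2h)\ll N^{1+\alpha+\epsilon}\qquad\text{for all }N>0.\]
The factor $\varpi(j)$ is what lets us avoid the Ramanujan conjecture. The conductor of $\pi\otimes\xi\chi_{j^2h}$ has norm $O(|jh|^2)$, so the convexity bound gives $\mathbf H(1)$.

\begin{lemma}\label{StepA}
Assume $\mathbf H(\alpha)$ and put $\beta=\alpha/(1+\alpha)$. For $J\geq1$ and $U,M>0$ we have
\[\sum_{|j|\leq J}\varpi(j)\sum_{|u|\leq U}|\cG(M_j;\ell j^2,u)|^2\lec JMU+|\ell|(JM)^{2+\beta}.\]
The lengths $M_j\leq M$ and the data may depend on $j$, but not on $u$.
\end{lemma}

\begin{proof}
We may assume $U\geq 1$ and $M_j\geq\frac14$. For $H\geq U$, majorize the condition $|u|\leq U$ by $W_0(|u|/H)$. For each $j$, apply Lemma \ref{Transform} with $k=1$, $\xi=1$ and
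\[\alpha_1(m)=\alpha_2(m)=\mathbf 1_{m\in C,\,(m,\mathfrak n)=1}\,\overline{\lambda_0(m)g(m)\chi_m(\ell j^2)V(|m|/M_j)}.\]
The main terms contribute $\lec JMH$ in total. By \eqref{twisted}, the Gauss sums in $\cS_i$ cancel and leave the factor $\overline{\chi_m(d^2f^2)}$. Hence, with new data,
\[|\cS_i|^2\leq\varpi(df)\Big|\cP\Big(\frac{M_j}{|df|};\frac{h\ell j^2d^2}{e}\Big)\Big|^2\lec\varpi(df)\frac{M_j}{|df|}\cL_A\Big(\frac{h\ell j^2d^2}{e}\Big).\]
Write $d=ed_1$. The argument of $\cL_A$ is $(jd_1)^2h\ell e$, and its norm is at most $N=T^\epsilon|\ell|(JM)^2/H$. Summing over $f$ by Lemma \ref{Coefficients}(iv), we find that the errors contribute
\[\lec J+H\sum_{|e|\leq 4M}\frac{\varpi(e)}{|e|}\sum_{\substack{j,d_1,h\\ |(jd_1)^2h\ell e|\leq N}}\varpi(jd_1)\cL_A\big((jd_1)^2h\ell e\big)\lec J+HN^{1+\alpha}.\]
Here we grouped $jd_1$ by the divisor bound and used $\mathbf H(\alpha)$. Now take $H=U+|\ell|(JM)^{1+\beta}$. Since $2+2\alpha-\alpha(1+\beta)=2+\beta$, the lemma follows.
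\end{proof}

\begin{lemma}\label{StepB}
$\mathbf H(\alpha)$ implies $\mathbf H(\beta)$, where $\beta=\alpha/(1+\alpha)$.
\end{lemma}

\begin{proof}
Take $T=2N$ with $N\geq1$. The range $|t|>N$ in $\cL_A$ is handled by convexity, so fix $|t|\leq N$. By a dyadic subdivision, it suffices to treat $|j|\leq J$ and $|h|\leq H$ with $J^2H\ll N$.

Apply the balanced approximate functional equation \cite[Theorem 5.3]{IK} to $\pi\otimes\xi\chi_{j^2h}$. Its two sums are complex conjugates. Write their coefficients as a convolution by \eqref{factor}, and insert a smooth dyadic partition in the variable carrying $\lambda_0$. Then write the cutoff function as a Mellin integral on the line $\Re(s)=\epsilon$. The series $1/E$ is summed trivially, and we obtain
\begin{equation}\label{AFEbound}
|L(\tfrac12+it,\pi\otimes\xi\chi_{j^2h})|^2\lec 1+\sum_{C\in R}\sum_M\frac1M\int_{-\infty}^\infty|\cP(M;j^2h)|^2e^{-v^2/2}\,dv.
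\end{equation}
Here $M$ runs over powers of $2$ up to $T^\epsilon JH(1+|t|)^{[K:\Q]}$. The weight in $\cP$ is a fixed dyadic weight times $x^{-1/2-\epsilon-i(t+v)}$, so it does not depend on $j$ or $h$.

Majorize $|h|\leq H$ by $W_0(|h|/H)$ and apply Lemma \ref{Transform} for each $j$, with $k=1$ and $\xi=1$. Calling the dual variable $u$, we now have
\[|\cS_i|^2\leq\varpi(df)\,\big|\cG\big(M/|df|;e(jf)^2,u\big)\big|^2.\]
Restrict to $F/2<|f|\leq F$ and group $jf$ by the divisor bound. Then use Lemma \ref{StepA}, with $JF$ in place of $J$ and $2M/(|d|F)$ in place of $M$. This gives
\begin{align*}
\sum_{|j|\leq J}\varpi(j)\sum_{|h|\leq H}|\cP(M;j^2h)|^2&\lec JHM+\frac HM\sum_{\substack{|d|\leq 4M\\ e\mid d}}\varpi(d)\frac{|d|}{|e|}\Big(\frac{J|e|M^3}{|d|^3H}+|e|\Big(\frac{JM}{|d|}\Big)^{2+\beta}\Big)\\
&\lec M\big(JH+JM+J^2H(JM)^\beta\big).
\end{align*}
We have $JM\lec N(1+|t|)^{[K:\Q]}$. So the weighted sum of \eqref{AFEbound} over $j$ and $h$ is $O(N^{1+\beta+\epsilon})$ times a power of $1+|t|$, as required.
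\end{proof}

Starting from $\alpha=1$, we obtain $\mathbf H(1/2),\mathbf H(1/3),\dots$, and therefore $\mathbf H(0)$. In particular Lemma \ref{StepA} holds with $\beta=0$. By \eqref{pointwise}, and by the last proof at $t=0$, we also have
\begin{equation}\label{second}
\sum_{|h|\leq H}|\cP(M;h)|^2\lec HM,\qquad \sum_{|h|\leq H}|L(\tfrac12,\pi\otimes\chi_h)|^2\ll H^{1+\epsilon}.
\end{equation}

\subsubsection{Amplification by $n$-th powers}

The second term of Lemma \ref{StepA} does not decrease with $U$. We now improve it when $U$ is small.

\begin{proposition}\label{Amplified}
With the notation of Lemma \ref{StepA}, we have
\[\sum_{|j|\leq J}\varpi(j)\sum_{|u|\leq U}|\cG(M_j;\ell j^2,u)|^2\lec JM\big(U+U^{1/n}(|\ell|JM)^{1-1/n}\big).\]
\end{proposition}

\begin{proof}
Call the left side $\Sigma$. We may assume $U\geq1$. Put $L=(|\ell|JM/U)^{1/n}$. If $L$ is bounded, the claim is Lemma \ref{StepA} with $\beta=0$. Otherwise there are $\gg L/\log L$ primes with $L/2<|p|\leq L$.

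For such a prime, separate the terms of $\cG$ with $p\nmid m$ from those with $p\mid m$. Since $\chi_m(p^n)=\mathbf 1_{p\nmid m}$, formula \eqref{twisted} gives
\[|\cG(M_j;\ell j^2,u)|^2\leq 2|\cG(M_j;\ell j^2,up^n)|^2+2\varpi(p)\big|\cG\big(M_j/|p|;\ell(jp)^2,u\big)\big|^2.\]
The first sum on the right has the original data. In the second, $C$ is replaced by $C[p]^{-1}$.

Multiply by $\varpi(j)$ and sum over $p,j,u$. In the first term, group $up^n$ and apply Lemma \ref{StepA} with $UL^n$ in place of $U$. In the second, group $jp$ and apply it with $JL$ and $2M/L$ in place of $J$ and $M$. We obtain
\[L\,\Sigma\lec JMUL^n+|\ell|(JM)^2=2|\ell|(JM)^2,\]
which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MeanValue}]
First fix $c_i=(m_i,k)$. Replace $m_i$ by $c_im_i$, $M_i$ by $M_i/|c_i|$, and $k$ by $kc_1c_2^{n-1}$. Then split the $m_i$ into classes. At the cost of a factor $Z^{O(1)}$, we are in the setting of Lemma \ref{Transform}, with
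\[|\cS_i|^2\leq\frac{\varpi(df)}{M_i}\big|\cG\big(M_i/|df|;k_i\ell_ief^2,h\big)\big|^2.\]
Put $U_0=M_1M_2/H$, so that $U_{d,e}\lec Z^{O(1)}U_0|e|/|d|$. Applying Proposition \ref{Amplified} to dyadic ranges of $f$ gives
\[\sum_f\sum_{|h|\leq U_{d,e}}|\cS_i|^2\lec Z^{O(1)}\frac{\varpi(d)|e|}{|d|^2}\big(U_0+U_0^{1/n}M_i^{1-1/n}\big)\leq Z^{O(1)}\frac{\varpi(d)|e|}{|d|^2}M_i\,\Phi\Big(\frac{U_0}{M_i}\Big)^2.\]
Now $U_0/M_1=M_2/H$ and $U_0/M_2=M_1/H$. By the Cauchy--Schwarz inequality,
\[\mathcal E\lec Z^{O(1)}H\,\Phi(M_1/H)\Phi(M_2/H)\sum_{|d|\leq 4M_1}\frac{\varpi(d)\tau(dk)}{|d|},\]
and the last sum is $\lec 1$.
\end{proof}

\subsection{Main Term from $n$-th Powers}

From now on $T=X$ and $Z=X^\eta$, for a small constant $\eta>0$. We use Theorem \ref{MeanValue} only with $\epsilon=1/(100n^2)$. This fixes the powers of $Z$ that it produces, and we choose $\eta$ afterwards.

Write $\lambda=\lambda_1*\lambda_0$ in $\cA$ and $\cB$. Let $\cA_Z$ and $\cB_Z$ be the parts in which the argument $k$ of $\lambda_1$ satisfies $|k|\leq Z$.

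\begin{lemma}\label{Truncation}
With $h$ running over $X/2\leq|h|\leq 3X$, we have
\[\sum_h|\cA_Z(h)|^2\lec X,\qquad \sum_h\big(|\cA(h)-\cA_Z(h)|+|\cB(h)-\cB_Z(h)|\big)\lec XZ^{-1/20}.\]
\end{lemma}

\begin{proof}
Insert a smooth dyadic partition in the argument of $\lambda_0$. The pieces with $M>X^{3/2}$ and the terms with $|k|>X^{3/2}$ are negligible. Write $V_\pi$ as an integral on $\Re(s)=\epsilon$. The integrand is then a sum over $k$ multiplied by sums $M^{-1/2}\cP(M;h)$. The first bound follows from \eqref{second} and Lemma \ref{Coefficients}(i).

If $\lambda_1(k)\neq0$, the radical of $k$ has norm $O(|k|^{1/2})$. So \eqref{PV} and Lemma \ref{Coefficients}(i), (ii) give
\[\sum_hW_0\Big(\frac{|h|}{3X}\Big)\Big|\sum_{Z<|k|\leq X^{3/2}}\frac{\lambda_1(k)\chi_k(h)}{|k|^{1/2+s}}\Big|^2\lec XZ^{-1/10}+X^{3/4}.\]
The second bound follows from this, \eqref{second} and the Cauchy--Schwarz inequality.
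\end{proof}

Let $w$ be a smooth function with $\mathbf 1_{[1,2]}\leq w\leq\mathbf 1_{[1-1/Z,2+1/Z]}$ and $w^{(j)}\ll_jZ^j$. In $\cM_1$, replace $\cA$ by $\cA_Z$, the sharp cutoff by $w(|q|/X)$, and $\mu^2(q)$ by $\sum_{d^2\mid q,\,|d|\leq Z}\mu(d)$. The last two changes affect $\lec X/Z$ ideals $q$, each with a coefficient $\lec1$. Detecting $[q]=1$ by characters and using Lemma \ref{Truncation}, we get
\[\cM_1=\frac1{\#R}\sum_\xi\sum_{|d|\leq Z}\mu(d)\sum_uw\Big(\frac{|d^2u|}X\Big)\xi(d^2u)\chi_r(d^2u)\cA_Z(d^2u)+O(XZ^{-1/21}).\]

Open $\cA_Z$ as in the proof of Lemma \ref{Truncation}. Only the pieces with $M\leq X^{1+\delta+\epsilon}$ matter. Apply Theorem \ref{MeanValue} with $kr$ in place of $k$ and
\[H=X/|d|^2,\qquad W(x)=w(x)x^{2s},\qquad \ell_1=d^2,\qquad M_1=M,\qquad M_2=1,\qquad \alpha_2=\mathbf 1_{m=1}.\]
The errors total $Z^{O(1)}X^{1+\delta/2-1/(2n)+4\epsilon}$, which is $O(X/Z)$ if $\eta$ is small. The main terms add up to
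\[\frac{\rho X}{\#R}\sum_{\substack{|k|\leq Z,\ m\\ kmr\approx1}}\frac{\lambda_1(k)\lambda_0(m)}{|km|^{1/2}}\frac{\varphi(kmr)}{|kmr|}\sum_{\substack{|d|\leq Z\\(d,kmr)=1}}\frac{\mu(d)}{|d|^2}\int_0^\infty w(x)V_\pi\Big(\frac{|km|}{X^{1+\delta}x^2}\Big)dx.\]
The series $\sum_{mr\approx1}\lambda^+(m)|m|^{-9/20}$ converges, by Lemma \ref{Coefficients}(ii) with $v'=1$ and finitely many Euler factors changed. We may therefore complete the sums over $k$ and $d$ and replace the integral by $1$, with an error $O(XZ^{-1/20})$. The result is $C_\pi(r)X/L_S(\frac12,\pi)$. This proves the first part of Theorem \ref{Asymptotics}.

\begin{lemma}\label{Nonzero}
We have $C_\pi(1)\neq0$. The function $f_\pi(r)=C_\pi(r)/C_\pi(1)$ is multiplicative, and its values on the powers of $p$ determine $\pi_p$.
\end{lemma}

\begin{proof}
For $r=1$, the sum in \eqref{constant} is an absolutely convergent product of the factors
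\[1+\frac{|p|}{|p|+1}\sum_{j\geq1}\frac{\lambda(p^{nj})}{|p|^{nj/2}}.\]
With $x=|p|^{-25n/64}$, such a factor differs from $1$ by at most $\frac{|p|}{|p|+1}\cdot\frac{(n+1)x}{(1-x)^2}$. Recall that $|p|\equiv1\pmod n$. If $n=3$, then either $|p|=4$ and $x<\frac15$, or $x<\frac17$. If $n\geq4$, then $x<(n+1)^{-3/2}$. In each case the difference is less than $1$, so $C_\pi(1)\neq0$.

Multiplicativity follows from the Euler product. Put $t_j=\sum_{i\equiv j\,(n)}\lambda(p^i)|p|^{-i/2}$. For $j\geq1$ we have $f_\pi(p^j)=|p|t_{-j}/(1+|p|t_0)$. These values determine $t_0$, and then every $t_j$. So they determine
\[\sum_{j\bmod n}t_j\zeta^j=\big(1-\lambda(p)\zeta|p|^{-1/2}+\omega(p)\zeta^2|p|^{-1}\big)^{-1}\]
for each $n$-th root of unity $\zeta$. Since $n\geq3$, they determine $\lambda(p)$ and $\omega(p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Independence}, given Theorem \ref{Main}]
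By Lemma \ref{Nonzero} and strong multiplicity one, any two of the functions $f_{\pi_i}$ differ at powers of infinitely many primes. They are therefore linearly independent. Indeed, suppose not, and take a shortest relation among those that hold for all $r$ prime to some ideal $d$. It has at least two terms, say $f_{\pi_1}$ and $f_{\pi_2}$. Choose $p\nmid d$ and $j$ with $f_{\pi_1}(p^j)\neq f_{\pi_2}(p^j)$. Comparing the relation at $r$ and at $rp^j$ gives a shorter one, valid for $(r,dp)=1$, which is a contradiction.

Hence $\sum_iz_iC_{\pi_i}(r)\neq0$ for some $r$. The corollary now follows from Theorem \ref{Main}, the Cauchy--Schwarz inequality and \eqref{second}.
\end{proof}

\section{The Dual Sum}

By Lemma \ref{Truncation} we may replace $\cB$ by $\cB_Z$ in $\cM_2$. With a negligible error we may also replace $V_\pi(x/B)$ by $V_\pi(x/B)W_0(x/X^{1-\delta/2})$. If $n\neq 4$, let $D(h)$ be the resulting sum.

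If $n=4$, put $Y=(\log X)^{A_0}$ for a large constant $A_0$, and let $D(h)$ be that sum with the further factor $1-W_0(x/Y)$. We show in Section \ref{quartic} that the terms so removed contribute $O(X/\log X)$.

In both cases, for large $X$,
\[D(h)=\sum_{|m|\leq X}c_m\chi_m(h),\qquad c_m\ll\lambda^+(m)|m|^{-1/2}.\]
We must bound
\[\cM_2'=\sum_{\substack{q\in\cF_n\\X<|q|\leq2X}}\chi_q(r)\omega(q)g(q)^2\overline{D(q)}.\]
Put $\D_\ell=\sum_mc_m\chi_m(\ell)\X(m)$. By Lemma \ref{Coefficients}(iii), $\E|\D_\ell|^2\ll\log X$.

\begin{lemma}\label{DualMoment}
If $\eta$ is small enough, then for $|j|,|\ell_1|,|\ell_2|\leq Z$ and $X/Z\leq H\leq 4X$ we have
\[\sum_uW_0\Big(\frac{|u|}H\Big)\chi_j(u)D(\ell_1u)\overline{D(\ell_2u)}=\rho\widetilde W_0(1)H\,\E\big[\X(j)\D_{\ell_1}\overline{\D_{\ell_2}}\big]+O(XZ^{-10}).\]
\end{lemma}

\begin{proof}
Fix the arguments $k,k'$ of $\lambda_1$ in the two factors, and split the arguments of $\lambda_0$ dyadically. Apply Theorem \ref{MeanValue} with the twist $jkk'^{\,n-1}$ and with $M_1,M_2\ll X^{1-\delta/2}$. The errors total $Z^{O(1)}X^{1-\delta/(2n)+2\epsilon}$, and $\delta/(2n)=1/(4n^2)>2\epsilon$.
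\end{proof}

Let $\Pi$ be the set of primes with $y<|p|\leq z$, where
\[y=\exp\big((\log\log X)^2\big),\qquad z=X^{1/(\log\log X)^2}.\]
By Mertens' theorem,
\[\Delta:=\prod_{p\in\Pi}\Big(1-\frac1{|p|}\Big)\asymp\frac{(\log\log X)^4}{\log X}.\]

\subsection{Conductors with No Prime Factor in $\Pi$}

Let $\mathcal R$ be the set of $h$ with $|h|\leq2X$ and no prime factor in $\Pi$. Put $b=2\lceil10\log\log X\rceil$. Let $\sum'_d$ denote a sum over products of at most $b$ distinct primes of $\Pi$. Such $d$ have norm $X^{o(1)}\leq Z$.

By Bonferroni's inequality, $\mathbf 1_{\mathcal R}(h)\leq W_0(|h|/2X)\sum'_{d\mid h}\mu(d)$. Hence Lemma \ref{DualMoment} and \eqref{model} give
\[\sum_{h\in\mathcal R}|D(h)|^2\leq2\rho\widetilde W_0(1)X\sum_{m\approx m'}c_m\overline{c_{m'}}\,\frac{\varphi(mm')}{|mm'|}\sideset{}{'}\sum_{(d,mm')=1}\frac{\mu(d)}{|d|}+O(XZ^{-9}).\]
The inner sum equals $\prod_{p\in\Pi,\,p\nmid mm'}(1-1/|p|)$, up to an error of at most
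\[\frac{(\log\log X)^{b+1}}{(b+1)!}\leq(\log X)^{-2}.\]
After multiplication by $\varphi(mm')/|mm'|$, it is therefore $O(\Delta)$. By Lemma \ref{Coefficients}(iii),
\[\sum_{h\in\mathcal R}|D(h)|^2\ll X\Delta\log X.\]
The same sieve, with \eqref{PV} for $j=1$, gives $\#\mathcal R\ll X\Delta$. So the ideals $q\in\mathcal R$ contribute $O(X\Delta(\log X)^{1/2})$ to $\cM_2'$. This is the bound claimed in Theorem \ref{Asymptotics}.

\subsection{The Remaining Conductors}

Let $\nu_\Pi(u)$ be the number of primes of $\Pi$ dividing $u$. If $q$ is squarefree and $\nu_\Pi(q)\geq1$, Ramar\'e's identity reads
\[1=\sum_{q=pu,\ p\in\Pi}\frac1{1+\nu_\Pi(u)}.\]
By \eqref{twisted}, $g(pu)^2=g(p)^2g(u)^2\langle u,p\rangle^2\chi_{p^4}(u)$. The last factor vanishes when $p\mid u$, so it also enforces coprimality.

Fix the class of $p$, and hence that of $u$. Restrict to $P/2<|p|\leq P$, where $y\leq P\leq2z$. Remove the condition $X<|pu|\leq2X$ by \cite[Lemma 13.11]{IK}, at the cost of a factor $\log X$. The ideals $q\notin\mathcal R$ then contribute
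\[\ll(\log X)^2\max_{P,\beta}\sum_{|u|\leq4X/P}\Big|\sum_{P/2<|p|\leq P}\beta_p\chi_{p^4}(u)\overline{D(pu)}\Big|,\]
where $|\beta_p|\leq1$ and $\beta$ is supported on one class. By the Cauchy--Schwarz inequality and Lemma \ref{DualMoment}, the square of the sum over $u$ is
\[\ll\frac{X^2}{P^2}\,\E|\mathbb S|^2+X^2Z^{-9},\qquad\text{where}\qquad\mathbb S=\sum_p\beta_p\X(p^4)\overline{\D_p}.\]
So these conductors contribute $O(X/\log X)$, once we prove the following.

\begin{lemma}\label{Variance}
We have $\E|\mathbb S|^2\ll P^2(\log X)^{-6}$.
\end{lemma}

\begin{proof}[Proof for $n\neq4$]
Expand the square as a sum over $p,p'$. The terms with $p=p'$ give $O(P\log X)$. A term with $p\neq p'$ is at most the sum of $|c_mc_{m'}|$ over
\[p\nmid m,\qquad p'\nmid m',\qquad p^4m'\approx p'^{\,4}m.\]
Since $n\nmid4$, these conditions force $p\mid m'$ and $p'\mid m$. Bound the sum by an Euler product, as in Lemma \ref{Coefficients}(iii). The factors at $p$ and $p'$ are each $O(P^{\theta-1/2})$, and the others multiply to $O(\log X)$. Thus $\E|\mathbb S|^2\ll P^{1+2\theta}\log X$, which suffices because $P\geq y$.
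\end{proof}

This proves Theorem \ref{Asymptotics} for $n\neq4$.

\section{The Quartic Case}\label{quartic}

For $n=4$ the factor $\chi_{p^4}(u)$ does not oscillate. The saving comes instead from the M\"obius function when $m$ is small, and from $\chi_m(p)$ when $m$ is large.

\begin{lemma}\label{Jacobi}
Let $n=4$. There is a unitary Hecke character $\Xi$ of $K$ such that $g(q)^2=\mu(q)\Xi(q)$ for all $q\in\cF_4$.
\end{lemma}

\begin{proof}
The character $\chi_q^2$ is real, so its global root number is $1$. It is trivial at $S$, so $\varepsilon^S(\chi_q^2)=1$. Therefore
\[g(q)^2=\prod_{p\mid q}\frac{\varepsilon_p(\chi_{q,p})^2}{\varepsilon_p(\chi_{q,p}^2)}=\prod_{p\mid q}\frac{J_p}{|p|^{1/2}}.\]
Here $J_p=J(\psi,\psi)$ is the Jacobi sum of the restriction $\psi$ of $\chi_{q,p}^{-1}$ to the units. This restriction is the quartic residue symbol modulo $p$ or its inverse. Which one occurs depends only on the normalization of the reciprocity map. By Weil's theorem \cite{Weil} over $\Q(i)$ and the Hasse--Davenport lifting relation, $p\mapsto-J_p|p|^{-1/2}$ is a unitary Hecke character of $K$.
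\end{proof}

The terms removed at the start of Section 4 therefore contribute
\[\ll\sum_{|m|\leq4Y}\frac{\lambda^+(m)}{|m|^{1/2}}\sum_\xi\Big|\sum_{X<|q|\leq2X}\mu(q)\,(\omega\,\Xi\,\xi)(q)\,\chi_{rm^3}(q)\Big|.\]
We use the Siegel--Walfisz theorem over $K$ in the following form. If $\Psi$ is a fixed unitary Hecke character, and $\psi$ is a ray class character whose modulus has norm at most $(\log X)^{A}$, then $\sum_{|q|\leq X}\mu(q)\Psi(q)\psi(q)\ll_AX(\log X)^{-A}$. This follows in the usual way from the classical zero-free region and Siegel's theorem; see \cite{Mitsui} and \cite[Section 5.10]{IK}. Since $Y$ is a power of $\log X$, the removed terms contribute $O(X/\log X)$, as claimed.

For the remaining terms we need a weak large sieve inequality.

\begin{lemma}\label{WeakSieve}
Let $N,P\geq1$, and let $|\beta_p|\leq1$ be supported on primes in one class. Then
\[\sum_{|a|\leq N}\mu^2(a)\Big|\sum_{|p|\leq P}\beta_p\chi_a(p)\Big|^2\ll NP^2\min(N,P)^{-1/2}.\]
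\end{lemma}

\begin{proof}
By reciprocity and the large sieve of Blomer, Goldmakher and Louvel \cite[Theorem 1.3]{BGL}, the left side is
\[\ll(NP)^\epsilon\big(N+P+(NP)^{2/3}\big)P.\]
This suffices if $N\leq P^3$ and $P\leq N^3$. Expanding the square and using \eqref{PV} gives the bound $(N+P^{2+\epsilon})P$. The same argument for the dual form gives $(P+N^{2+\epsilon})P$. These cover the other two cases.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Variance} for $n=4$]
Now $\X(p^4)$ is the indicator of the event $\X(p)\neq0$, and it is independent of $\D_p$. Replacing it by $1$ changes $\mathbb S$ by $O((P\log X)^{1/2})$ in $L^2$ norm. Put $\Theta(m)=\sum_p\overline{\beta_p}\chi_m(p)$, which is $O(P)$. Then
\[\E|\mathbb S|^2\ll P\log X+P\sum_{m\approx m'}|c_mc_{m'}|\,|\Theta(m)|.\]
Recall that $c_m=0$ for $|m|\leq Y$. Write $m=av$ and $m'=av'$, where $a$ is the product of the large primes dividing both $m$ and $m'$ exactly once. The pair $v,v'$ is then as in Lemma \ref{Coefficients}(ii). By that lemma and \eqref{RS}, the terms with $|v|>Y^{1/2}$ contribute $O(P^2Y^{-1/40}\log X)$.

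In the other terms $|a|>Y^{1/2}$. For fixed $v$, apply Lemma \ref{WeakSieve} in dyadic ranges, with coefficients $\overline{\beta_p}\chi_v(p)$. Since $P\geq Y$, the Cauchy--Schwarz inequality and \eqref{RS} give
\begin{align*}
\sum_{Y^{1/2}<|a|\leq X}\frac{|\lambda_0(a)|^2}{|a|}|\Theta(av)|&\leq\Big(\sum_{|a|\leq X}\frac{|\lambda_0(a)|^4}{|a|}\Big)^{1/2}\Big(\sum_{Y^{1/2}<|a|\leq X}\frac{\mu^2(a)|\Theta(av)|^2}{|a|}\Big)^{1/2}\\
&\ll PY^{-1/8}(\log X)^{O(1)}.
\end{align*}
The sum over $v,v'$ converges. Hence $\E|\mathbb S|^2\ll P^2Y^{-1/40}(\log X)^{O(1)}$, where the exponent of $\log X$ does not depend on $A_0$. Taking $A_0$ large proves the lemma.
\end{proof}

This completes the proof of Theorem \ref{Asymptotics}, and hence of Theorem \ref{Main}, for every $n\geq3$.

\end{document}
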